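\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\newcommand{\dd}{\,{\rm d}}
\newcommand\R{{\mathbb{R}}}
\newcommand\Sp{{\mathbb{S}^{n-1}}}
\renewcommand\div{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up for Temam's approximation of NS]
{Finite-time blow-up for Temam's non-solenoidal approximation to the Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that Temam's non-solenoidal approximation of the Navier--Stokes equations develops singularities in every dimension $n\ge3$, for every value of the penalty parameter. The solution starts from rest and is driven by a smooth, compactly supported force. It concentrates at the rate dictated by the energy, far from the parabolic one: all the $L^q$-norms with $q>2$ blow up, and for $n=3$ the velocity grows like $(T-t)^{-3/5+o(1)}$. The proof rests on an exact reduction of the inviscid system to a controlled Hamilton--Jacobi equation. For $n\ge5$ we also prove blow-up without any force, as predicted numerically by Plech\'a\v c and \v Sver\'ak.
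\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

This paper deals with the regularity problem for the system
\begin{equation}
\label{eq:temam}
\begin{cases}
\partial_t u^\epsilon-\Delta u^\epsilon+u^\epsilon\cdot\nabla u^\epsilon+\frac12u^\epsilon\div u^\epsilon-\frac1\epsilon\nabla\div u^\epsilon=f,\qquad x\in\R^n,\ t>0,\\
u^\epsilon(x,0)=u_0(x),
\end{cases}
\end{equation}
which R.~Temam~\cite{Tem68} introduced in order to compute Navier--Stokes flows without imposing incompressibility. For fixed $\epsilon>0$ it is a local semilinear parabolic system, with the scaling and the energy identity of Navier--Stokes. Its weak solutions converge, along subsequences, to Leray solutions as $\epsilon\to0$, see~\cite{Tem68,Rus12}. L.~Brandolese~\cite{Bra17} showed that for $f=0$ and $n\le4$ they are eventually smooth, and that they can decay more slowly than Navier--Stokes flows.

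Whether smooth solutions stay smooth in the meantime has remained unknown. P.~Plech\'a\v c and V.~\v Sver\'ak~\cite{PleS03} raised this question for a family of models having \eqref{eq:temam} as an endpoint. They proved that radial, compactly supported data produce no singularity if $n\le4$, and gave numerical evidence of radial blow-up for $n\ge5$. See \cite{Hou20a,Hou20b} for later work on such systems and \cite{AdeMP26} for a recent account. To our knowledge, no finite-energy solution of \eqref{eq:temam} with smooth data has been proved to blow up, in any dimension.

Singularities are known for models without an energy identity~\cite{Mon01,GalP09}, for Tao's nonlocal averaged equation~\cite{Tao16} and for a shell model~\cite{Pal26}. Forced singularities of the Euler equations were built by C\'ordoba and Mart\'inez-Zoroa~\cite{CorM23}. Very recently OpenAI~\cite{OAI26} obtained blow-up for the three-dimensional Navier--Stokes equations with a smooth force. In the version of Lei and Ren~\cite{LeiR26}, the velocity at the singular point grows like $(T-t)^{-(1+\delta)/2}$, with $0<\delta<1/200$. This does not carry over to \eqref{eq:temam} by perturbation. Indeed, the pressure $P$ corresponds to $-\frac1\epsilon\div u^\epsilon$, so that the additional nonlinear term has relative size $\epsilon(T-t)|P|$, which is unbounded for those solutions. An announcement by Alp\"oge and Buckmaster of unforced type~I blow-up for Navier--Stokes is also reported in~\cite{LeiR26}. We use none of these results.

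Our main result, Theorem~\ref{th:main}, gives blow-up for \eqref{eq:temam} with a smooth force, for all $n\ge3$ and all $\epsilon>0$. The singularity is of a different nature: viscosity is negligible by a full power of $T-t$, and no $L^q$-norm with $q>2$ stays bounded. It is modelled on the explicit solution
\begin{equation}
\label{eq:core}
u(x,t)=-\frac{x}{\gamma(T-t)},\qquad \gamma=\frac{n+2}2.
\end{equation}
The difficulty is to localize it. In the inviscid system, the direction of $u$ is carried at the speed $u$, whereas disturbances of its amplitude travel at the speed $\frac32u$. The effect of a radial cut-off therefore reaches the distance $(T-t)^{3/(n+2)}$ from the origin. For $n=3$ this is below the viscous scale, and the collapse is stopped.

We shall protect the core \eqref{eq:core} by infinitely many thin layers of particles, each aimed at a point slightly off the origin. Such flows are exactly described by a Hamilton--Jacobi equation, in which the targets act as a control. The main tool is a relaxation property of this equation, Theorem~\ref{th:relax}. It allows layers carrying very little energy to do the work of much heavier ones, and it may be of independent interest.

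\section{On a controlled Hamilton--Jacobi equation}
\label{sec:HJ}

Let $p(\psi)\in\R^n$, and let $a(\psi,\cdot)\ge0$ be a smooth function on $\Sp$. We consider the equation
\begin{equation}
\label{eq:HJ}
\partial_\psi\tau=a\Bigl(\psi,\frac{x-p}{|x-p|}\Bigr)\frac{\bigl((p-x)\cdot\nabla\tau\bigr)^3}{\gamma^3|x-p|^{n+2}}.
\end{equation}
In Section~\ref{sec:inviscid}, $\tau(\psi,x)$ will be the time at which the layer labelled by $\psi$ passes through $x$. Here $\psi$ is the evolution variable.

We take $|p|<1<|x|$ and write $z=1/|x|$, $\sigma=x/|x|$. Adding the sphere at infinity, we work on $X=[0,1)\times\Sp$. Put $\tau=-|x|^\gamma F$ and
\[
Q=F-\frac z\gamma\partial_zF,\qquad
Q_p=(1-z\,p\cdot\sigma)Q-\frac z\gamma\,p\cdot\nabla_\sigma F,\qquad
\omega_p=\frac{\sigma-zp}{|\sigma-zp|}.
\]
Then $(p-x)\cdot\nabla\tau=\gamma|x|^\gamma Q_p$, and \eqref{eq:HJ} becomes
\begin{equation}
\label{eq:HJF}
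\partial_\psi F+E_{p(\psi),a(\psi)}=0,\qquad E_{p,a}=a(\omega_p)\,|\sigma-zp|^{-2\gamma}Q_p^3 .
\end{equation}

Let $J^1$ and $J^2$ be the spaces of $1$-jets and $2$-jets of functions on $X$. By a Hamiltonian we mean a smooth function $H$, on an open subset of $\{Q>0\}\subset J^1$, that depends on $\partial_zF$ only through $z\partial_zF$. The domain of $E_{p,a}$ is by definition $\{Q>0,\ Q_p>0\}$. In local coordinates $x$ on $X$, with $\pi=\partial_xF$, the characteristics of $\partial_\psi F+H=0$ solve
\[
\dot x=H_\pi,\qquad \dot F=\pi\cdot H_\pi-H,\qquad \dot\pi=-H_x-H_F\,\pi .
\]
We append to this system the Riccati equation for $\partial_x^2F$, obtained by differentiating the equation twice. The result is a vector field on $J^2$, which is tangent to $\{z=0\}$ and depends linearly on $H$. Its flow will be called the flow of $H$. The reason for working in $J^2$ is that no caustic forms as long as this flow exists: the characteristic map of a smooth datum remains a local diffeomorphism, since its differential solves a linear differential equation along each trajectory.

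A \emph{control} is a piecewise smooth path $(p,a)$ defined for $\psi\in[0,1]$. The corresponding \emph{control flow} is the flow of \eqref{eq:HJF} from $\psi=0$ to $\psi=1$.

\begin{definition}
A smooth map $\Phi$ from an open subset of $J^2$ to $J^2$ is \emph{attainable} if, for every compact subset $\mathcal K$ of its domain, there are control flows defined on $\mathcal K$ that converge to $\Phi$ uniformly on $\mathcal K$, with all their derivatives. A Hamiltonian is attainable if its flow maps at all positive times are.
\end{definition}

In the limits below, the domains may vary, provided they eventually contain each compact subset of the limit domain.

\begin{lemma}
\label{lem:closure}
\mbox{}
\begin{enumerate}
\item Compositions and $C^\infty_{\rm loc}$-limits of attainable maps are attainable.
\item Each $E_{p,a}$ is attainable. Sums, nonnegative multiples and $C^\infty_{\rm loc}$-limits of attainable Hamiltonians are attainable. The forward flow maps of a smooth family $H(\psi)$ of attainable Hamiltonians are attainable.
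\item The approximating controls can be taken smooth, with $a>0$, equal to $(0,a_0)$ near $\psi=0$ and to $(0,a_1)$ near $\psi=1$, where $a_0,a_1>0$ are prescribed constants.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescaling $\psi$ amounts to multiplying $a$ by a constant, so controls can be concatenated. Together with a diagonal argument, this gives (1). Part (2) follows from (1), from the Lie--Trotter formula, from the approximation of $H(\psi)$ by piecewise constant families, and from the smooth dependence of flows on their vector fields. For (3), insert two short intervals carrying the prescribed values, add a small constant to $a$ between them, and smooth out the jumps. At a jump from $p_-$ to $p_+$, both $Q_{p_\pm}$ are positive on the trajectories issued from $\mathcal K$. As $Q_p$ is affine in $p$, it stays positive for $p$ near the segment $[p_-,p_+]$.
\end{proof}

The control $p=0$, $a=1$ has the Hamiltonian $Q^3$, which describes radial flows. The next theorem says that one can do much better on bounded sets, at no cost at infinity.

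\begin{theorem}
\label{th:relax}
Let $M\ge0$ be a smooth function on $X$, with compact support in $\{0<z<1\}$. Then the Hamiltonian
\[
H_M=\frac{Q^3}{\sqrt{1-MQ^6}},\qquad\text{defined for } Q>0,\quad MQ^6<1,
\]
is attainable.
\end{theorem}

Let $\mathcal R$ be the class of the Hamiltonians $H=H(z,\sigma,Q)\ge0$, defined on an open set of values of $(z,\sigma,Q)$, such that $c(\sigma)H$ is attainable for every smooth $c\ge0$. Thus $Q^3\in\mathcal R$. Let $G$ be the solution of
\[
G(\lambda)=1+\lambda G(\lambda)^3,\qquad G(0)=1.
\]
It is smooth on $[0,\frac4{27})$, where $3\lambda G(\lambda)^2<1$. For a function $m\ge0$ on $X$ we set $H^{[m]}=H\,G(mH^2)$, with domain $\{mH^2<\frac4{27}\}$.

\begin{lemma}
\label{lem:sweep}
Let $e\in\Sp$, and let $m\ge0$ be smooth, with compact support in $\{0<z<1,\ \sigma\ne\pm e\}$. If $H\in\mathcal R$, then $H^{[m]}\in\mathcal R$.
\end{lemma}

\begin{proof}
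For $c(\sigma)>0$ we have $cH\in\mathcal R$ and $cH^{[m]}=(cH)^{[m/c^2]}$, and the case $c\ge0$ follows by a limit. So it is enough to show that the time-one map of $H^{[m]}$ is attainable. Let $\mu\in C_c^\infty((0,1))$ with $0\le\mu\le1$, and let $\Phi$ be the flow of
\[
W_0(s)=(\mu(s)H)^{[m]}
\]
from $s=0$ to $s=1$. As $\mu\to1$ in $L^1$, $\Phi$ converges to that time-one map. We may therefore fix $\mu$ and a compact subset $\mathcal K$ of the domain of $\Phi$, and approximate $\Phi$ on $\mathcal K$. The idea is to let $H$ act in a thin front that sweeps the sphere from $e$ to $-e$. A very weak beam crossing this steep front then has an effect of order one.

\emph{Choice of the beam.} Take $p=\rho e$, with $\rho>0$ so small that $Q_p>0$ on all the trajectories of $W_0$ issued from $\mathcal K$. Set
\[
\xi=-e\cdot\sigma,\qquad \kappa=-\frac z\gamma\,p\cdot\nabla_\sigma\xi=\frac{\rho z}{\gamma}(1-\xi^2)\ge0 .
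\]
On a half-line issued from $p$ and not contained in $\R e$, the function $\xi$ has a positive derivative. Hence $(\xi,\omega_p)$ is a diffeomorphism from $\{0<z<1,\ \sigma\neq\pm e\}$ onto an open subset of $\R\times(\Sp\setminus\{\pm e\})$. We can thus find $a\in C_c^\infty(\R\times\Sp)$, $a\ge0$, such that $\alpha(\psi)=a(\psi,\omega_p)|\sigma-zp|^{-2\gamma}$ satisfies
\begin{equation}
\label{eq:beam}
\alpha(\xi)\,\kappa^3=m\qquad\text{on }X.
\end{equation}
For small $\delta>0$, consider the equation
\begin{equation}
\label{eq:sweep}
\partial_\psi F+\frac1\delta\,\mu\Bigl(\frac{\psi-\xi}\delta\Bigr)H+\delta^2\alpha(\psi)Q_p^3=0,\qquad -2\le\psi\le2,
\end{equation}
in the region $Q_p>0$. Its flow $\Phi_\delta$ is attainable by Lemma~\ref{lem:closure}. We claim that $\Phi_\delta\to\Phi$ on $\mathcal K$.

\emph{Inside the front.} Put $s=(\psi-\xi)/\delta$, $F(\psi,\cdot)=\widetilde F(s,\cdot)$ and $W=-\partial_s\widetilde F$. This change of variables does not affect $Q$, hence it does not affect $H$. If $\widetilde Q_p$ is the quantity $Q_p$ computed from $\widetilde F$ at fixed $s$, then
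\[
Z\equiv\delta Q_p=\kappa W+\delta\widetilde Q_p .
\]
So \eqref{eq:sweep} is equivalent to
\begin{equation}
\label{eq:implicit}
W=\mu(s)H+\alpha(\xi+\delta s)\bigl(\kappa W+\delta\widetilde Q_p\bigr)^3 .
\end{equation}
By \eqref{eq:beam}, for $\delta=0$ this reads $W=\mu H+mW^3$. The root $W_0$ is simple, because $3mW_0^2<1$. Near the trajectories issued from $\mathcal K$, and for $0\le s\le1$, the implicit function theorem gives a root $W_\delta$, which is smooth in $\delta$, in $s$ and in the $1$-jet of $\widetilde F(s,\cdot)$. Consequently, the flow of $\partial_s\widetilde F+W_\delta=0$ from $s=0$ to $s=1$ converges to $\Phi$ near $\mathcal K$, with all its derivatives.

A point of $J^2$ determines, through the equation, the full $2$-jet of the solution in all the variables, and the characteristic curves of these jets do not depend on the coordinates. Along them, \eqref{eq:implicit} gives
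\[
\delta\,\frac{{\rm d}s}{{\rm d}\psi}=1-3\kappa\alpha Z^2=1-3mW_0^2+O(\delta)>0 .
\]
So they are trajectories of \eqref{eq:sweep}, with $\psi$ increasing. They lie in $\{Q_p>0\}$, since
\[
Z\,(1-\kappa\alpha Z^2)=\kappa\mu H+\delta\widetilde Q_p>0 .
\]

\emph{Outside the front.} For $s\le0$ and for $s\ge1$, the Hamiltonian in \eqref{eq:sweep} reduces to $\delta^2\alpha Q_p^3$. There, the trajectories move by $O(\delta^2)$ in $J^2$, and $\psi-\xi$ increases at the rate $1+O(\delta^2)$. Each trajectory thus crosses the front exactly once, transversally. On $s=0$ and $s=1$, the derivative $\partial_\psi F$ and its first derivatives are $O(\delta^2)$. Hence $W$ is the root $W_\delta$ there, and the $2$-jets of $F(\psi,\cdot)$ and $\widetilde F(s,\cdot)$ differ by $O(\delta^2)$. All these bounds hold with any number of derivatives with respect to the initial jet. Composing the three parts of the motion proves the claim.
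\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:relax}]
By a partition of unity on the sphere, write $M=2m_1+2m_2$, where $m_1$ and $m_2$ satisfy the assumption of Lemma~\ref{lem:sweep} for two different axes. Starting from $Q^3$, apply $N$ times the operation $H\mapsto H^{[m_1/N]}$, and next $N$ times $H\mapsto H^{[m_2/N]}$. The result belongs to $\mathcal R$. Since
\[
H^{[m/N]}=H+\frac mNH^3+O(N^{-2}),
\]
this is a consistent one-step scheme for the equations $\dot H=m_1H^3$ and $\dot H=m_2H^3$, each solved for a unit time. These equations decrease $H^{-2}$ by $2m_1$ and $2m_2$. As $N\to\infty$, the scheme converges to $(Q^{-6}-M)^{-1/2}=H_M$ in $C^\infty_{\rm loc}(\{Q>0,\ MQ^6<1\})$.
\end{proof}

Enlarging a control system by limits of its flows is a classical device of geometric control~\cite{Jur97}, brought to fluid mechanics in~\cite{AgrS05}. Our bundles of straight lines with arbitrary densities are reminiscent of the Mikado flows of~\cite{DanS17}.

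\section{Statement of the main result}
\label{sec:main}

\begin{theorem}
\label{th:main}
Let $n\ge3$ and $\epsilon>0$. There exist a force $f\in C_c^\infty(\R^n\times(0,\infty))$, vanishing for $t\ge1$, and a solution $u^\epsilon$ of \eqref{eq:temam} with $u_0=0$, with the following properties. The solution is supported in $\{|x|\le1\}$, it is smooth on $\R^n\times[0,1]$ except at the point $(0,1)$, and
\begin{equation}
\label{eq:energy}
u^\epsilon\in L^\infty\bigl((0,1),L^2(\R^n)\bigr)\cap L^2\bigl((0,1),H^1(\R^n)\bigr).
\end{equation}
As $t\uparrow1$,
\begin{equation}
\label{eq:rates}
\|u^\epsilon(t)\|_q=(1-t)^{-\frac n{n+2}\left(1-\frac2q\right)+o(1)},\qquad\text{for all } 2<q\le\infty .
\end{equation}
Moreover, for all $\beta>\frac2{n+2}$, all $N$, and $t$ close to $1$,
\begin{equation}
\label{eq:profile}
\Bigl|u^\epsilon(x,t)+\frac2{n+2}\,\frac x{1-t}\Bigr|\le C_{\beta,N}|x|^N\qquad\text{if } |x|\le(1-t)^\beta .
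\end{equation}
\end{theorem}

Strong solutions being unique, the Cauchy problem with these data has no global strong solution. For $n=3$, the critical norm $\|u^\epsilon(t)\|_3$ grows like $(1-t)^{-1/5+o(1)}$, and the supercritical norms with $2<q<3$ blow up as well. So the energy estimate cannot be improved to any higher Lebesgue exponent.

\begin{remark}
The force vanishes to infinite order at $t=1$. Restarting at a time close to $1$, we obtain blow-up from a datum in $C_c^\infty(\R^n)$, with a force as small as we wish in any given $C^k$-norm. By scaling, the support can be placed in any ball, so the theorem also applies to the torus and to the Dirichlet problem in any domain.
\end{remark}

We are not able to remove the force when $n=3$ or $4$. In higher dimensions it can be removed by an elementary argument, which confirms the blow-up observed numerically in~\cite{PleS03}.

\begin{proposition}
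\label{prop:high}
Let $n\ge5$, $\epsilon>0$ and $f=0$. There is a constant $C_n$ with the following property. If $u_0=-U_0(|x|)\,x/|x|$ belongs to $C_c^\infty(\R^n)$ and
\[
\int_0^1U_0(r)\,r^{5/2}(1-r)^5\dd r\ge C_n\Bigl(1+\frac1\epsilon\Bigr),
\]
then the strong solution of \eqref{eq:temam} blows up in finite time.
\end{proposition}

From now on we write
\[
B(u,v)=u\cdot\nabla v+\tfrac12u\div v,\qquad \mathcal Au=\Delta u+\tfrac1\epsilon\nabla\div u .
\]
In Sections~\ref{sec:step} and~\ref{sec:inviscid} we construct a collapsing solution of $\partial_tv+B(v,v)=0$. In Section~\ref{sec:linear} we solve the linearized equation around it, and in Section~\ref{sec:proof} we restore the viscosity.

\section{One step of the collapse}
\label{sec:step}

Let $y=\log|x|=-\log z$, so that $Q=F+\partial_yF/\gamma$. For $c>0$, the set $X_c=\{y\ge c\}$, including $z=0$, is compact in $X$. We fix a smooth function $F_*(y)$ such that
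\[
F_*(3)=0,\qquad F_*'>0\ \text{ for } y<4,\qquad F_*=1\ \text{ for } y\ge4,\qquad Q_*\equiv F_*+\frac{F_*'}\gamma>0 .
\]
For instance, one can take $F_*=\frac12(1-e^{\gamma(3-y)})$ for $y\le3$. We look for a control that dilates this profile by a factor $e^h$, while reducing its amplitude only by $e^{-\theta h}$, with $\theta$ small. We also need the characteristics to be compressed as little as possible.

\begin{proposition}
\label{prop:step}
Let $j$ be a large integer and $\theta=1/j$. There exist $h\in(0,\frac14)$, a norm $\|\cdot\|_{(j)}$ equivalent to that of $C^j(X_1)$, and a metric $\mathfrak g_j$ equivalent to ${\rm d}y^2+{\rm d}\sigma^2$, for which the following holds. For all small enough $r>0$, set
\[
\mathcal B=\{F^0\in C^\infty(X_1)\colon\|F^0-F_*\|_{(j)}\le r\}.
\]
There are a map $\mathcal T\colon\mathcal B\to\mathcal B$, continuous for the $C^\infty$ topology, and a smooth control with $a>0$, equal to $(0,1)$ near $\psi=0$ and to $(0,e^{2\theta h})$ near $\psi=1$, such that, for all $F^0\in\mathcal B$:
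\begin{enumerate}
\item Equation \eqref{eq:HJF} has a smooth solution $F$ on $[0,1]\times X_2$ starting from $F^0$. We have $F<0$ for $y\le\frac{11}4$, and $Q,Q_p\ge c>0$, with $c$ independent of $F^0$. For each $l\ge2$, the $C^l$-norms of $F$ and $\mathcal TF^0$ are bounded in terms of that of $F^0$.
\item $\mathcal TF^0(y,\sigma)=e^{\theta h}F(1,y+h,\sigma)$ for $y\ge\frac52$.
\item For $y\ge2$, let $g(y,\sigma)$ be the starting point of the characteristic that reaches $(y+h,\sigma)$ at $\psi=1$. Then $|Dg|_{\mathfrak g_j}\le e^{\theta h}$.
\end{enumerate}
\end{proposition}

The rest of this section is devoted to the proof.

\subsection{A self-similar solution of the relaxed equation}

For $y\ge0$, set
\[
k=\frac{F_*+F_*'/\theta}{Q_*^3}.
\]
Then $k=1$ for $y\ge4$. Since $Q_*-1\le F_*'/\gamma$, we have
\[
(k-1)Q_*^3=\Bigl(\frac1\theta-\frac1\gamma\Bigr)F_*'-Q_*(Q_*+1)(Q_*-1)\ge\Bigl(\frac1\theta-C\Bigr)F_*'.
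\]
So $k>1$ on $[0,4)$ if $j$ is large. Notice also that $Q_*^2k\ge1$. Given a smooth function $d\ge0$, with compact support in $[0,4)$, let
\begin{equation}
\label{eq:U}
U=\frac{3\theta}\gamma Q_*^2\,(k^3+d^2)\ge\frac{3\theta}\gamma .
\end{equation}
When $d=0$, there is $y_0\in(3,4)$ such that $U<1$ on $[y_0,\infty)$. We can therefore choose $d$ so that $V=U-1$ satisfies
\begin{equation}
\label{eq:V}
V>0\ \text{ on }[0,y_0),\qquad V<0\ \text{ on }(y_0,\infty),\qquad V'(y_0)=0 .
\end{equation}
Indeed, prescribe $V=(y_0-y)^3$ near $y_0$, take $d$ large enough to the left, and cut $d$ off to the right.

For $0<\nu\le\frac12$, let $k_1=k-\nu\zeta$ and $k_2=k+(1-\nu)\zeta$, where the smooth function $\zeta\ge0$ is defined by
\[
\zeta\sqrt{\nu(1-\nu)\bigl(3k+(1-2\nu)\zeta\bigr)}=d .
\]
Then
\begin{equation}
\label{eq:moments}
(1-\nu)k_1+\nu k_2=k,\qquad (1-\nu)k_1^3+\nu k_2^3=k^3+d^2 .
\end{equation}
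As $\nu\zeta\le\sqrt\nu\,d$, we can fix $\nu$ so small that $k_1,k_2\ge1$. Both functions equal $1$ for $y\ge4$.

Fix $h>0$ with $h\sup U\le\frac14$, so that $h<\frac14$. For $0\le s\le h$, $y\ge\frac12$ and $i=1,2$, put
\[
M_i(s,y)=e^{6\theta s}\bigl[Q_*^{-6}(1-k_i^{-2})\bigr](y-s),
\]
and cut these functions off for $y<\frac12$. By Theorem~\ref{th:relax} and Lemma~\ref{lem:closure}, the flow $\Phi_0$ of
\[
H(s)=\theta e^{2\theta s}\bigl[(1-\nu)H_{M_1(s)}+\nu H_{M_2(s)}\bigr]
\]
from $s=0$ to $s=h$ is attainable. On the jet of the function $\bar F=e^{-\theta s}F_*(y-s)$ we have $1-M_iQ^6=k_i^{-2}$. Since $\partial_QH_M=3Q^2(1-MQ^6)^{-3/2}$, identities \eqref{eq:moments} give, for $y\ge\frac12$,
\[
H=\theta e^{-\theta s}(Q_*^3k)(y-s)=-\partial_s\bar F,\qquad \partial_QH=\gamma U(y-s).
\]
Thus $\bar F$ solves $\partial_sF+H=0$. In particular, $\Phi_0$ is defined on a compact neighborhood $\mathcal K$ of the $2$-jets of $F_*$ over $X_1$.

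\subsection{Linear stability}

Writing a perturbation of $\bar F$ as $e^{-\theta s}\varphi(s,y-s,\sigma)$, we find the linearized equation
\[
\partial_s\varphi+V\partial_y\varphi+(\gamma U-\theta)\varphi=0 .
\]
At time $h$, its solution with datum $\varphi$ is given on $X_{3/2}$ by $L\varphi=w\cdot(\varphi\circ g_0)$. Here $g_0\colon X_{3/2}\to X_{5/4}$ is the flow of $V\partial_y$ at time $-h$, and $0<w\le e^{-2\theta h}$ by \eqref{eq:U}.

By \eqref{eq:V}, there is a cut-off $0\le\chi_0\le1$, equal to $1$ near $y_0$ and supported where $|V'|\le\theta/j$. Define $\varrho(y)>0$ by $\varrho'/\varrho=-(1-\chi_0)V'/V$. Then $\varrho$ is constant for $y\ge4$, and
\begin{equation}
\label{eq:metric}
V'+V\varrho'/\varrho\ge-\theta/j .
\end{equation}
We set $\mathfrak g_j=\varrho^2{\rm d}y^2+{\rm d}\sigma^2$. Inequality \eqref{eq:metric} persists if $\varrho$ is multiplied by a positive nonincreasing function, equal to $1$ for $y\le4$ and to a multiple of $e^{-y}$ for large $y$. This gives a second metric $\mathfrak h$, which is smooth on $X_1$ up to $z=0$. The left-hand side of \eqref{eq:metric} is the rate at which the flow of $V\partial_y$ stretches radial lengths. Hence $|Dg_0|\le e^{\theta h/j}$ for both metrics.

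Let $0\le\chi(y)\le1$ vanish for $y\le2$ and equal $1$ for $y\ge\frac52$. With derivatives and norms taken with respect to $\mathfrak h$, we get, for $0\le i\le j$,
\[
\sup|\nabla^i(\chi L\varphi)|\le e^{-\theta h}\sup|\nabla^i\varphi|+C\sum_{l<i}\sup|\nabla^l\varphi| .
\]
So, if $\lambda>0$ is small enough, the norm $\|\varphi\|_{(j)}=\sum_{i\le j}\lambda^i\sup_{X_1}|\nabla^i\varphi|$ satisfies
\begin{equation}
\label{eq:contraction}
\|\chi L\varphi\|_{(j)}\le e^{-\theta h/2}\|\varphi\|_{(j)} .
\end{equation}

\subsection{The invariant ball}

Choose a control as in Lemma~\ref{lem:closure}(3), whose flow $\Phi$ is within $r^2$ of $\Phi_0$ in $C^j(\mathcal K)$. For small $r$, the $2$-jets of any $F^0\in\mathcal B$ lie in $\mathcal K$. So the characteristic maps $\Gamma_\psi\colon X_1\to X$ of $F^0$ are local diffeomorphisms, for $0\le\psi\le1$. Along characteristics, $\dot z=\partial E_{p,a}/\partial(\partial_zF)\le0$. At $\psi=1$, the image of the sphere $y=1$ lies in $\{y\le\frac54+O(r)\}$, so it stays in $\{y<\frac32\}$ for all $\psi$. It follows that $\Gamma_\psi$ is a covering over $X_{3/2}$. The number of its sheets does not depend on $\psi$, hence it is one.

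The method of characteristics now provides a smooth solution $F$ on $[0,1]\times X_{3/2}$, with the $C^l$-bounds and the continuous dependence asserted in the proposition. The lower bounds for $Q$ and $Q_p$ follow from the compactness of $\mathcal K$. As $F$ decreases with $\psi$, it is negative for $y\le\frac{11}4$. We set
\[
\widehat F(y,\sigma)=e^{\theta h}F(1,y+h,\sigma),\qquad \mathcal TF^0=F_*+\chi\,(\widehat F-F_*).
\]
Then (1) and (2) hold.

Let us check that $\mathcal TF^0\in\mathcal B$. The constants below do not depend on $r$ or on the control. We compare jets at different points by means of the global chart $(1+z)\sigma\in\R^n$. Let $\varphi=F^0-F_*$, and let $\Gamma=g^{-1}$ be the map $\Gamma_1$ followed by $y\mapsto y-h$. The point $\Gamma(x)$, and the $1$-jet of $\widehat F-F_*$ at this point, are smooth functions of $x$ and of the $1$-jet $J^1\varphi(x)$. These functions are within $O(r^2)$, in $C^j$, of those associated with $\Phi_0$. Taylor's formula at $\varphi=0$ then gives, in $C^{j-1}$,
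\[
\Gamma=g_0^{-1}+O(r),\qquad J^1(\widehat F-F_*)\circ\Gamma=J^1(L\varphi)\circ g_0^{-1}+O(r^2).
\]
Consequently $g=g_0+O(r)$ in $C^{j-1}(X_2)$ and, in the same space,
\[
J^1(\mathcal TF^0-F_*)=J^1(\chi L\varphi)\circ\bigl({\rm Id}+O(r)\bigr)+O(r^2).
\]
By the chain rule and \eqref{eq:contraction}, for small $r$,
\[
\|\mathcal TF^0-F_*\|_{(j)}\le\|\chi L\varphi\|_{(j)}+Cr^2\le e^{-\theta h/2}r+Cr^2\le r .
\]

Finally, $g$ and $g_0$ preserve $\{z=0\}$. Their $z$-components are thus $zb$ and $zb_0$, where $b_0>0$ and $b=b_0+O(r)$ in $C^1(X_2)$. Their $y$-components are $y-\log b$ and $y-\log b_0$. Hence $|Dg|_{\mathfrak g_j}\le e^{\theta h/j}+O(r)$, which gives (3) and completes the proof of Proposition~\ref{prop:step}.

\section{A collapsing solution of the inviscid system}
\label{sec:inviscid}

In this section and in the next one, the blow-up time is $t=0$. We work on
\[
\Omega=\{(x,t)\colon 0<|x|\le1,\ -1\le t\le0\}.
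\]

\subsection{From the Hamilton--Jacobi equation to the velocity field}

\begin{lemma}
\label{lem:hodograph}
Let $\tau$ be a smooth solution of \eqref{eq:HJ}, where $p$ and $a>0$ are smooth and $(p-x)\cdot\nabla\tau>0$. Define $\Psi(x,t)$ by $\tau(\Psi,x)=t$. Then
\[
v(x,t)=\frac{p-x}{(p-x)\cdot\nabla\tau}\,\bigg|_{\psi=\Psi(x,t)}
\]
solves $\partial_tv+B(v,v)=0$. The label $\Psi$ is constant along the trajectories of $v$. The trajectories of $\frac32v$ are the characteristics of \eqref{eq:HJ}, described with $\psi$ decreasing.
\end{lemma}

\begin{proof}
Equation \eqref{eq:HJ} reads $\partial_\psi\tau=(b\cdot\nabla\tau)^3$. In polar coordinates $x=p+\ell\omega$, the field $b$ is $-\gamma^{-1}a(\psi,\omega)^{1/3}\ell^{-(n-1)/3}\omega$. For fixed $\psi$,
\[
B(b,b)=\Bigl(\frac32|b|\,\partial_\ell|b|+\frac{n-1}{2\ell}|b|^2\Bigr)\omega=0 .
\]
We have $v=\Theta\,b(\Psi,x)$, with $\Theta(x,t)=1/(b\cdot\nabla\tau)$. Differentiating $\tau(\Psi,x)=t$ gives
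\[
\partial_t\Psi=\Theta^3,\qquad \Theta^2+b\cdot\nabla\Psi=0 .
\]
So $\partial_t\Psi+v\cdot\nabla\Psi=0$, and
\[
\partial_tv+B(v,v)=\Bigl(\partial_t\Theta+\frac32\Theta\,b\cdot\nabla\Theta+\frac12\Theta^2\,\partial_\psi b\cdot\nabla\Psi\Bigr)b
=\frac{\partial_t(\Theta^2+b\cdot\nabla\Psi)}{2\Theta}\,b=0 .
\]
Along a trajectory of $\frac32v$ we have ${\rm d}\Psi/{\rm d}t=-\frac12\Theta^3$. Hence ${\rm d}x/{\rm d}\psi=-3(b\cdot\nabla\tau)^2b$, which is the characteristic equation.
\end{proof}

\subsection{Gluing infinitely many steps}

We apply Proposition~\ref{prop:step} for each $j\ge j_0$, and write $h_j$, $\mathcal B_j$, $\mathcal T_j$. We choose the radii successively, in such a way that $\mathcal B_{j+1}\subset\mathcal B_j$ and that all the elements of $\mathcal B_{j_0}$ exceed $\frac12$ for $y\ge4$. Let $K_j\ge2$ be a bound for the following quantities: the $C^j$-norms of the control and of the solutions $F$, the suprema of $1/a$, $1/Q$ and $1/Q_p$, and the equivalence constant of $\mathfrak g_j$. We have no estimate on $K_j$, and we compensate for this by repeating each step many times. Choose integers $N_j$ such that
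\begin{equation}
\label{eq:Nj}
N_jh_j\ge j,\qquad K_{j_0}K_{j_0+1}\cdots K_{j+1}\le e^{N_jh_j/j}.
\end{equation}
Let $j(1)\le j(2)\le\dots$ be the sequence that takes each value $j$ exactly $N_j$ times, and set
\[
R_i=\exp\Bigl(-\sum_{l\le i}h_{j(l)}\Bigr),\qquad A_i=\exp\Bigl(\sum_{l\le i}\frac{h_{j(l)}}{j(l)}\Bigr).
\]
By \eqref{eq:Nj}, $R_i\to0$, $A_i\to\infty$ and
\begin{equation}
\label{eq:tame}
A_i\,K_{j_0}\cdots K_{j(i)}\le C_\eta R_i^{-\eta}\qquad\text{for every }\eta>0 .
\end{equation}

There exist $F_i^0\in\mathcal B_{j(i)}$ such that $F_{i-1}^0=\mathcal T_{j(i)}F_i^0$ for all $i\ge2$. To see this, start from $F_I^0=F_*$ and define $F^0_i$ for $i<I$ by this relation. Given $i$ and $l$, pick $i'\ge i$ with $j(i')\ge l$. Then $F_{i'}^0$, and therefore $F_i^0$, is bounded in $C^l$ independently of $I\ge i'$. It remains to let $I\to\infty$ along a diagonal subsequence.

Let $F_i$ be the solution issued from $F_i^0$, and $(p_i,a_i)$ its control. For $-i\le\psi\le1-i$ we set
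\begin{equation}
\label{eq:tau}
\tau(\psi,x)=-A_i|x|^\gamma F_i(\psi+i,z,\sigma),\qquad\text{where now}\quad z=\frac{R_i}{|x|}.
\end{equation}
This solves \eqref{eq:HJ} with the control $(R_ip_i,A_i^{-2}a_i)$. On both sides of $\psi=1-i$, this control equals $(0,A_{i-1}^{-2})$. By Proposition~\ref{prop:step}(1)--(2), the two definitions of $\tau(1-i,\cdot)$ give the same set $\{\tau\le0\}$ and agree near it. So $\tau$ is smooth near $\{\tau\le0\}$.

Fix $0<|x|\le1$. As $A_i\to\infty$, the increasing function $\tau(\cdot,x)$ tends to $-\infty$ as $\psi\to-\infty$. It can be continued as long as it is nonpositive, and during step $i$ this requires $|x|>e^{2}R_i$. The latter fails for $i=1$, so $\tau(\cdot,x)$ reaches the value $0$. Lemma~\ref{lem:hodograph} thus defines a smooth inviscid solution on $\Omega$. In step $i$, it is given by
\begin{equation}
\label{eq:v}
v=\frac{|x|^{1-\gamma}}{\gamma A_i}\,\frac{zp_i-\sigma}{Q_{p_i}} .
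\end{equation}

\subsection{Estimates}

Let $R(x,t)=R_i$ when $-i<\Psi(x,t)\le1-i$. Then $R\le|x|$. We write $\phi\lesssim\phi'$ if, for every $\eta>0$, we have $\phi\le C_\eta R^{-\eta}\phi'$ on $\Omega$. Let $S^m$ and $S_0^m$ be the spaces of the smooth functions on $\Omega$ such that, respectively,
\[
|\partial_x^\alpha\partial_t^l\phi|\lesssim|x|^{m-|\alpha|-\gamma l},\qquad
|\partial_x^\alpha\partial_t^l\phi|\lesssim\Bigl(\frac R{|x|}\Bigr)^{1/4}|x|^{m-|\alpha|-\gamma l},
\]
for all $\alpha$ and $l$. Clearly $S_0^m\subset S^m$ and $S^m\cdot S_0^{m'}\subset S_0^{m+m'}$. For $\phi\in S_0^m$, the positive power of $R$ absorbs the loss:
\begin{equation}
\label{eq:poly}
|\partial_x^\alpha\partial_t^l\phi|\le C_{\eta,\alpha,l}\,|x|^{m-|\alpha|-\gamma l-\eta}\qquad\text{for every }\eta>0 .
\end{equation}
Moreover, $|t|\lesssim|x|^\gamma$ by \eqref{eq:tame} and \eqref{eq:tau}. If $|x|\le|t|^\beta$ with $\beta>1/\gamma$, this gives $R^\eta\le C_\eta|x|^{\gamma-1/\beta}$ for every $\eta>0$. Hence, for $\phi\in S_0^m$ and all $N$,
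\begin{equation}
\label{eq:flat}
\partial_x^\alpha\partial_t^l\phi=O(|x|^N)\qquad\text{in the region }|x|\le|t|^\beta .
\end{equation}
In particular, $\phi$ extends smoothly by zero to $\{x=0,\ t<0\}$.

\begin{proposition}
\label{prop:v}
We have $|x|^{2-\gamma}\lesssim-x\cdot v$, and
\[
v\in S^{1-\gamma},\qquad |v|^{-1}\in S^{\gamma-1},\qquad \gamma t\,v-x\in S_0^1,\qquad \nabla^2v\in S_0^{-1-\gamma}.
\]
In particular, $v$ extends smoothly to $\{x=0,\ t<0\}$, where it vanishes.
\end{proposition}

\begin{proof}
In the variables $(\psi,x)$, the operators $\partial_t$ and $\nabla_x$ become $(\partial_\psi\tau)^{-1}\partial_\psi$ and $\nabla_x-(\nabla\tau/\partial_\psi\tau)\partial_\psi$. Here $\partial_\psi\tau=A_i|x|^\gamma E_{p_i,a_i}$. So, in step $i$, the operators $|x|^\gamma\partial_t$ and $|x|\nabla_x$ are smooth vector fields on $[0,1]\times X_2$, tangent to $\{z=0\}$. For large $i$, any fixed number of derivatives of their coefficients is bounded by a fixed power of $K_{j(i)}$. The first three assertions now follow from \eqref{eq:v} and \eqref{eq:tame}.

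Next,
\[
\frac{\gamma t\,v-x}{|x|}=F_i\,\frac{\sigma-zp_i}{Q_{p_i}}-\sigma .
\]
The right-hand side vanishes on $z=0$, where $Q_{p_i}=F_i>0$. So do its derivatives along the above vector fields, which are thus $\lesssim z=R/|x|$. Finally, $A_i|x|^{1+\gamma}\nabla^2v$ is a smooth function on $[0,1]\times X_2$ with the same kind of bounds. It vanishes on $z=0$, because $\gamma t\,\nabla^2v=\nabla^2(\gamma t\,v-x)$ and $t=-A_i|x|^\gamma F_i$.
\end{proof}

\section{The linearized equation}
\label{sec:linear}

\subsection{Two transport equations}

Let $c\in\{1,\frac32\}$ and $(x,t)\in\Omega$. For $t\le t'<0$, let $Y(t')$ be the trajectory of $cv$ with $Y(t)=x$, and let $R'=R(Y(t'),t')$. By Proposition~\ref{prop:v} and Lemma~\ref{lem:hodograph}, $Y(t')\neq0$, both $|Y|$ and $R'$ are nonincreasing, and
\begin{equation}
\label{eq:clock}
|Y|^{-\gamma}\le-C_\eta R'^{-\eta}\,\frac{{\rm d}}{{\rm d}t'}\log|Y| .
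\end{equation}

\begin{lemma}
\label{lem:flow}
For all $l\ge1$ and $\eta>0$, we have $|D_x^lY(t')|\le C_{l,\eta}R'^{-\eta}\,|Y(t')|\,|x|^{-l}$.
\end{lemma}

\begin{proof}
Let first $l=1$ and $c=1$. The map $\Lambda=(\Psi,\omega)$, where $\omega=(x-p(\Psi))/|x-p(\Psi)|$, is constant along the trajectory. Hence $D_xY=(D_x\Lambda(Y,t'))^{-1}D_x\Lambda(x,t)$, and $|D_x\Lambda|\lesssim|x|^{-1}$ as in the proof of Proposition~\ref{prop:v}. To invert $D_x\Lambda$, write $x=p(\psi)+\ell\omega$. At fixed time,
\[
\delta x=p'\,\delta\psi+\ell\,\delta\omega+\omega\,\delta\ell,\qquad \partial_\psi\tau\,\delta\psi+\nabla\tau\cdot\delta x=0 .
\]
Since $|x|^{\gamma-1}\lesssim|\omega\cdot\nabla\tau|$, these relations determine $\delta\ell$ and give $|(D_x\Lambda)^{-1}|\lesssim|x|$. This proves the bound.

Let now $l=1$ and $c=\frac32$. We must bound $D_xY$ by $C_\eta R'^{-\eta}$ in the metric $|{\rm d}x|^2/|x|^2={\rm d}y^2+{\rm d}\sigma^2$. The trajectory is a characteristic, with ${\rm d}x/{\rm d}\psi=-3(\partial_\psi\tau)v$. A variation $\delta x$ at fixed $t$ therefore corresponds to the variation $(I-3v\otimes\nabla\tau)\delta x$ at fixed $\psi$. As $v\cdot\nabla\tau=1$, the inverse of this matrix is $I-\frac32v\otimes\nabla\tau$, and both matrices are $\lesssim1$. So it is enough to estimate the characteristic map between two values of $\psi$.

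Let $R'=R_i$. The first and the last step met by the trajectory contribute at most a fixed power of $K_{j_0}\cdots K_{j(i)}$, provided each $K_j$ also bounds the differentials of the characteristic maps between any two values of $\psi$ within a step of type $j$, in the metric ${\rm d}y^2+{\rm d}\sigma^2$. These differentials are bounded uniformly on $\mathcal B_j$, since the characteristic vector fields are tangent to $z=0$ and bounded in $C^2$. We include this bound in the definition of $K_j$, which precedes the choice of $N_j$. By Proposition~\ref{prop:step}(3), each complete step of type $j$ contributes at most $e^{h_j/j}$ in the metric $\mathfrak g_j$. The metric has to be changed only when the type changes. The total is bounded by $A_i(K_{j_0}\cdots K_{j(i)})^C$, and we conclude by \eqref{eq:tame}.

For $l\ge2$ we argue by induction. We have $\frac{{\rm d}}{{\rm d}t'}D^lY=c\,Dv\,D^lY+\Sigma_l$, where $\Sigma_l$ is a sum of terms $D^mv\,(D^{l_1}Y,\dots,D^{l_m}Y)$ with $m\ge2$ and $l_1+\dots+l_m=l$. Hence $|\Sigma_l|\le C_\eta R'^{-\eta}|Y|^{1-\gamma}|x|^{-l}$. Duhamel's formula, the case $l=1$ and \eqref{eq:clock} yield
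\[
|D^lY(t')|\le C_\eta R'^{-3\eta}\,|Y(t')|\,|x|^{-l}\log\frac{|x|}{|Y(t')|}.
\]
The logarithm is at most $\log(1/R')$, and $\eta$ is arbitrary.
\end{proof}

\begin{lemma}
\label{lem:transport}
Let $c\in\{1,\frac32\}$, $m\ge\frac12$ and $k\in S_0^{m-\gamma}$. The equation $\partial_t\phi+c\,v\cdot\nabla\phi=k$ has a solution $\phi\in S_0^m$.
\end{lemma}

\begin{proof}
Set $\phi(x,t)=-\int_t^0k(Y(t'),t')\dd t'$. By Lemma~\ref{lem:flow} and the chain rule,
\[
\bigl|D_x^l[k(Y(t'),t')]\bigr|\le C_{l,\eta}R'^{\,1/4-\eta}\,|Y|^{m-\gamma-1/4}\,|x|^{-l}.
\]
Take $\eta<\frac18$. Using \eqref{eq:clock}, and next $R'\le R(x,t)$, we obtain
\[
|D_x^l\phi|\le C_{l,\eta}R^{1/4-2\eta}|x|^{-l}\int_0^{|x|}\rho^{m-1/4}\,\frac{{\rm d}\rho}\rho\le C_{l,\eta}R^{1/4-2\eta}|x|^{m-1/4-l}.
\]
These integrals converge locally uniformly at $t'=0$. Indeed, the part where $|Y|\le\rho$ contributes $O(\rho^{m-1/4})$, and the integrand is bounded where $|Y|\ge\rho$. This justifies the differentiations and shows that $\phi$ solves the equation. The time derivatives are then estimated from $\partial_t\phi=k-c\,v\cdot\nabla\phi$.
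\end{proof}

\subsection{A factorization}

Let $\mathcal Lw=\partial_tw+B(v,w)+B(w,v)$. This system is only weakly hyperbolic. However, it splits into scalar transport equations when $w$ is expressed through a Lagrangian displacement, a classical substitution in hydrodynamic stability~\cite{FriR60}.

\begin{proposition}
\label{prop:linear}
Let $m\ge\frac12$ and $k\in S_0^{1-2\gamma+m}$. The system $\mathcal Lw=k$ has a solution $w\in S_0^{1-\gamma+m}$.
\end{proposition}

\begin{proof}
Let $D_t=\partial_t+v\cdot\nabla$. The operator $D_t+\frac12\div v$ annihilates $v$ and $|v|$. For a vector field $\zeta$, set $w=D_t\zeta-\zeta\cdot\nabla v$. A direct computation gives
\[
D_tw+w\cdot\nabla v=D_t^2\zeta-\zeta\cdot\nabla(D_tv),\qquad \div w=D_t\div\zeta-\zeta\cdot\nabla\div v .
\]
Since $\mathcal Lw=D_tw+w\cdot\nabla v+\frac12w\div v+\frac12v\div w$, it follows that
\[
\mathcal Lw=\bigl(D_t+\tfrac12\div v\bigr)\bigl(D_t\zeta+\tfrac12v\div\zeta\bigr).
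\]
Furthermore, for a scalar function $\phi$,
\[
D_t(\phi v)+\tfrac12v\div(\phi v)=\bigl(\partial_t\phi+\tfrac32v\cdot\nabla\phi\bigr)v .
\]
By Lemma~\ref{lem:transport} and Proposition~\ref{prop:v}, we can successively solve
\[
D_t\zeta_0=\frac k{|v|},\qquad D_t\zeta_1=|v|\,\zeta_0,\qquad \partial_t\phi+\tfrac32v\cdot\nabla\phi=-\tfrac12\div\zeta_1,
\]
with $\zeta_0\in S_0^m$, $\zeta_1\in S_0^{m+1}$ and $\phi\in S_0^{m+\gamma}$. Then $\zeta=\zeta_1+\phi v\in S_0^{m+1}$ satisfies $D_t\zeta+\frac12v\div\zeta=|v|\zeta_0$. Hence $\mathcal Lw=k$, and $w\in S_0^{1-\gamma+m}$.
\end{proof}

\section{Proof of the main result}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\mathcal E(u)=\partial_tu+B(u,u)-\mathcal Au$, and let $\delta=\gamma-2$. The assumption $n\ge3$ enters here, through $\delta\ge\frac12$.

\emph{Viscous corrections.} By Proposition~\ref{prop:v}, $\mathcal E(v)=-\mathcal Av\in S_0^{1-2\gamma+\delta}$. Set $v_0=v$, and suppose that
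\[
v_{l-1}-v\in S_0^{1-\gamma+\delta},\qquad \mathcal E(v_{l-1})\in S_0^{1-2\gamma+l\delta}.
\]
Proposition~\ref{prop:linear} provides $w_l\in S_0^{1-\gamma+l\delta}$ such that $\mathcal Lw_l=-\mathcal E(v_{l-1})$. Then $v_l=v_{l-1}+w_l$ satisfies
\[
\mathcal E(v_l)=-\mathcal Aw_l+B(w_l,v_l-v)+B(v_{l-1}-v,w_l)\in S_0^{1-2\gamma+(l+1)\delta},
\]
so the induction continues.

We sum these corrections by Borel's method. Let $\chi\in C_c^\infty(\{|x|<1\})$ be equal to $1$ for $|x|\le\frac12$. As $\rho\to0$, the function $\chi(x/\rho)w_l$ tends to zero in each seminorm of $S_0^{1-\gamma+(l-1)\delta}$. If $\rho_l\to0$ fast enough, the field
\[
u_1=v+\sum_{l\ge1}\chi(x/\rho_l)\,w_l
\]
therefore satisfies $u_1-v_l\in S_0^{1-\gamma+(l+1)\delta}$ for all $l\ge0$. Consequently $\mathcal E(u_1)\in S_0^m$ for all $m$. By \eqref{eq:poly}, all the derivatives of $\mathcal E(u_1)$ are $O(|x|^N)$ for all $N$, uniformly for $t\in[-1,0]$.

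By \eqref{eq:flat}, $u_1$ is smooth for $|x|\le1$, $-1\le t\le0$, except at $(0,0)$. Apply \eqref{eq:poly} to $u_1-v$ and to $\nabla^2v$, and integrate the latter bound twice along rays, starting from the unit sphere. This gives
\begin{equation}
\label{eq:upper}
|u_1(x,t)|\le C_\eta|x|^{1-\gamma-\eta}\qquad\text{for every }\eta>0 .
\end{equation}
In the same way, using the equation of $v$ for its time derivatives, each derivative of $u_1$ is bounded by a power of $1/|x|$.

\emph{Localization.} Let $\mathcal F$ be the space of the smooth functions on $\R^n\times[-1,0]$ that are supported in $\{|x|\le1\}$ and vanish to infinite order on $x=0$. Set $u_2=\chi u_1$. Then $\mathcal E(u_2)\in\mathcal F$, and $\mathcal F$ is stable under multiplication by any derivative of $u_2$. The equation $\mathcal E(u_2+w)=0$ reads
\[
\partial_tw=-\mathcal E(u_2)+\mathcal Aw-B(u_2,w)-B(w,u_2)-B(w,w).
\]
With $w(\cdot,0)=0$, it determines recursively a formal Taylor series at $t=0$. The coefficients are smooth, supported in $\{|x|\le1\}$, and flat at $x=0$. By Borel's lemma, this is the Taylor series of some $w\in\mathcal F$. Then $\mathcal E(u_2+w)$ belongs to $\mathcal F$ and vanishes to infinite order on $t=0$.

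Let $\chi_1(t)$ be smooth, equal to $0$ near $t=-1$ and to $1$ for $t\ge-\frac12$. We define
\[
u^\epsilon(x,t)=\bigl[\chi_1\,(u_2+w)\bigr](x,t-1),\qquad f=\mathcal E(u^\epsilon),\qquad 0\le t\le1,
\]
and we extend $f$ by zero. Then $f\in C_c^\infty(\R^n\times(0,\infty))$, and $u^\epsilon$ solves \eqref{eq:temam} with $u_0=0$. For $t<1$ we have
\[
\frac12\frac{{\rm d}}{{\rm d}t}\|u^\epsilon\|_2^2+\|\nabla u^\epsilon\|_2^2+\frac1\epsilon\|\div u^\epsilon\|_2^2=\int f\cdot u^\epsilon\dd x,
\]
which implies \eqref{eq:energy}.

\emph{The profile and the rates.} We have $\gamma t\,v-x\in S_0^1$, $u_1-v\in S_0^{1-\gamma+\delta}$ and $w\in\mathcal F$. Moreover $|t|^{-1}\le|x|^{-1/\beta}$ when $|x|\le|t|^\beta$. So \eqref{eq:profile} follows from \eqref{eq:flat}. Let $2<q\le\infty$ and $\beta>1/\gamma$. By \eqref{eq:profile}, the $L^q$-norm of $u^\epsilon(t)$ on the ball $|x|\le(1-t)^\beta$ is comparable to
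\[
(1-t)^{\beta(1+n/q)-1}.
\]
By \eqref{eq:upper}, and since $1-\gamma=-n/2$, its $L^q$-norm outside this ball is at most
\[
C_\eta(1-t)^{\beta(n/q-n/2-\eta)}.
\]
As $\beta\downarrow1/\gamma$ and $\eta\downarrow0$, both exponents tend to $-\frac n{n+2}(1-\frac2q)$. This proves \eqref{eq:rates}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:high}]
We use Kaplan's test function method~\cite{Kap63}. By uniqueness, the strong solution has the form $-U(r,t)\,x/r$, with $r=|x|$ and $U=O(r)$ at the origin. Such fields are gradients, so that, with $\nu=1+\frac1\epsilon$,
\[
\partial_tU=\frac32U\partial_rU+\frac{n-1}{2r}U^2+\nu\Bigl(\partial_r^2U+\frac{n-1}r\partial_rU-\frac{n-1}{r^2}U\Bigr).
\]
Let $\varphi=r^{5/2}(1-r)^5$ and $I(t)=\int_0^1U\varphi\dd r$. Integrating by parts,
\[
I'=\int_0^1U^2\Bigl(\frac{n-1}{2r}\varphi-\frac34\varphi'\Bigr)\dd r+\nu\int_0^1U\Bigl(\varphi''-\frac{n-1}r\varphi'\Bigr)\dd r .
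\]
As $\varphi'\le\frac5{2r}\varphi$ and $n\ge5$, the first integral is at least $\frac18J$, where $J=\int_0^1U^2\varphi/r\dd r$. Next, $|\varphi''-\frac{n-1}r\varphi'|\le Cr^{1/2}(1-r)^3$. By the Schwarz inequality, the second integral is bounded by
\[
CJ^{1/2}\Bigl(\int_0^1r^{-1/2}(1-r)\dd r\Bigr)^{1/2},
\]
and also $I^2\le CJ$. Hence $I'\ge cI^2-C\nu^2$. If $I(0)\ge C_n\nu$, with $C_n$ large enough, then $I$ becomes infinite in finite time.
\end{proof}

We end with some comments on the scope of the method. The inviscid solution $v$ does not depend on $\epsilon$, and the proof of Theorem~\ref{th:main} applies without change to $\mathcal A=\Delta$, that is, to $\epsilon=\infty$. On the other hand, it relies on the exact form of Temam's nonlinearity, for which inviscid particles move along straight lines. Since $\div u^\epsilon(0,t)=-\frac{2n}{(n+2)(1-t)}$, the singularity is a compressive one, and the theorem says nothing about incompressible flows.

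Near the blow-up time, the role of the force is to protect from diffusion the very small deviations of the inner layers from the radial direction, until these layers are needed. Whether \eqref{eq:temam} can blow up with $f=0$ in dimensions three and four remains open. We also do not know whether the $o(1)$ in \eqref{eq:rates} can be removed, so that a positive amount of energy would concentrate at the singular point.

\end{document}
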